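```latex
\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cN}{{\cal N}}
\newenvironment{pf}{\noindent{\bf Proof}\hspace{8pt}}{\hfill$\Box$\par\bigskip}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1}\hspace{8pt}}

\begin{document}

\begin{center}
{\Large\bf Band edges of three-dimensional periodic}\\[3mm]
{\Large\bf Schr\"odinger operators with a centre of symmetry}\\[6mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove that if $V$ is a smooth, real, even potential on $\R^3$, periodic with
respect to an arbitrary lattice, then each endpoint of each spectral gap of
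$-\Delta+V$ is attained at only finitely many quasimomenta. No genericity or
smallness is assumed. More generally, the complex quasimomenta of the Bloch waves
with given energy and vanishing current form a discrete set. The proof combines a
description of the resonances at large imaginary quasimomenta with the maximum
principle on analytic sets. It follows that the simple Bloch eigenvalues below any
fixed energy have finitely many critical points, and that the Liouville property
holds at every gap edge.
\end{abstract}

\section{Introduction}

We study the edges of the spectral gaps of a periodic Schr\"odinger operator
$H=-\Delta+V$ on $L_2(\R^3)$. The spectrum of $H$ is the union of the ranges of the
band functions $k\mapsto\lambda_n(k)$, which are defined on a three-dimensional
torus, and a gap edge is an extreme value of one of them. The standard descriptions
of effective masses, Green's functions and impurity levels near an edge all assume
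that this value is attained on a finite set (see, for example, \cite{Kuc}). The
problem is to decide whether the assumption can fail, for instance because the
extremum is attained along a curve. We show that it cannot fail if $V$ is smooth
and has a centre of symmetry.

The bottom of the spectrum is attained only at $k=0$, in any dimension \cite{KS}.
This rests on positivity of the ground state, which has no counterpart at the other
edges. In two dimensions Filonov and Kachkovskiy \cite{FK1} proved finiteness at
all edges for a wide class of operators. For difference operators on $\Z^d$, under
conditions on the period lattice, the extremal sets have dimension at most $d-2$
\cite{Liu} \cite{FK2}, which still allows curves when $d=3$. The results for
continuous operators in higher dimensions concern generic potentials. Klopp and
Ralston \cite{KR} showed that an edge is generically attained by a single band, and
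Tao and Yang \cite{TY} have recently shown that the extrema are generically
isolated and non-degenerate. These theorems do not decide the question for a given
potential, and the potentials with a centre of symmetry form a nowhere dense set.
As far as we know, the three-dimensional problem has been open for this class,
which includes the smooth potentials with the symmetry of the diamond, rock salt
and close-packed structures. We settle it for the whole class. We do not settle it
for potentials without a centre of symmetry.

The general strategy is that of \cite{FK1} and goes back to Thomas \cite{Tho}. An
infinite set of extrema would extend to a complex analytic set of positive
dimension, and one seeks a contradiction at large $\im k$. In three dimensions the
number of plane waves which can resonate at a single complex $k$ is unbounded, and
one has no control over the direction in which the analytic set goes to infinity.
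We therefore do not describe all the resonances. Instead we use the maximum
principle to find a large piece of the analytic set on which they are simple. The
division of resonances into isolated plane waves and one-dimensional chains, the
latter governed by Hill operators, is familiar from high energy perturbation theory
\cite{ERT} \cite{FKT} \cite{Kar}. Hill operators also appear at complex infinity in
the work of B\"attig, Kn\"orrer and Trubowitz on Fermi surfaces \cite{BKT}.

Section~2 introduces the analytic set which contains the extrema. Section~3
contains the estimates on resonances. The main result, Theorem~\ref{tmain}, is
proved in Section~4 and is followed by its consequences for the spectrum. Section~5
treats variable coefficients and explains the role of the hypotheses.

\section{Stationary quasimomenta}

In this section we express the vanishing of the group velocity in a form which
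makes sense for complex quasimomenta.

Let $\Gamma$ be a lattice in $\R^3$ and let
$\Lambda=\{m\in\R^3: m\cdot\Gamma\subset2\pi\Z\}$ be the dual lattice. We call the
elements of $\Lambda$ {\em sites}. Throughout the paper $V$ is a real
$\Gamma$-periodic $C^\infty$-function with a centre of symmetry, which we place at
the origin. Thus $V(x)=V(-x)=\sum_{m\in\Lambda}V_me^{im\cdot x}$, where the
coefficients are real, decrease faster than any power and satisfy $V_m=V_{-m}$.

For $k,k'\in\C^3$ the product $k\cdot k'$ is bilinear, $k^2=k\cdot k$, and $|k|$ is
the hermitian norm. Define $H(k)$ on $l_2(\Lambda)$ by
\[
(H(k)f)_m=(k+m)^2f_m+(Vf)_m\;,\qquad (Vf)_m=\sum_{n\in\Lambda}V_{m-n}f_n\;,
\]
on the domain of $f$ with $\sum|m|^4|f_m|^2<\infty$. For real $k$ this operator is
self-adjoint with compact resolvent. Its eigenvalues
$\lambda_1(k)\leq\lambda_2(k)\leq\ldots$ are continuous $\Lambda$-periodic
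functions, and the union of their ranges is the spectrum of $H$ (see, for example,
\cite{RS}, Section~XIII.16). Since $V$ is even, $H(k)$ is symmetric for all complex
$k$ with respect to the bilinear form $\langle f,g\rangle=\sum f_mg_m$.

Let $\lambda\in\R$. We say that $k\in\C^3$ is {\em stationary} at the energy
$\lambda$ if there is an $f\neq0$ with
\begin{equation}
H(k)f=\lambda f\;,\qquad \sum_{m\in\Lambda}(k+m)\,f_m^2=0\;.\label{estat}
\end{equation}
The second sum is, up to a constant factor, the mean current of the Bloch wave
$\sum f_me^{i(k+m)\cdot x}$ paired with its reflection. Let $Z_\lambda$ denote the
set of stationary $k$. Replacing $k$ by $k+m$ only shifts the indices. Hence
$Z_\lambda$ is $\Lambda$-periodic, and in any argument we may move a chosen site to
the origin.

\begin{lemma}\label{ledge}
Let $k\in\R^3$ and let $\lambda$ be an eigenvalue of $H(k)$. Suppose either that
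$\lambda$ is an endpoint of a gap in the spectrum of $H$, or that
$\lambda=\lambda_n(k)$ is simple and $\nabla\lambda_n(k)=0$. Then $k\in Z_\lambda$.
\end{lemma}
\begin{pf}
Let $\xi\in\R^3$. The eigenvalues of $H(k+t\xi)$ near $\lambda$ can be labelled so
as to be analytic in $t$. Their derivatives at $t=0$ are the eigenvalues of the
form $2\sum\xi\cdot(k+m)|f_m|^2$ on the eigenspace (see \cite{Kat}, Chapter~VII).
Under either hypothesis these derivatives vanish; in the first case this is because
no branch can enter the gap. So the form is zero for each $\xi$. The matrix $H(k)$
is real, and therefore has a real eigenvector $f$ with eigenvalue $\lambda$. This
$f$ satisfies (\ref{estat}).
\end{pf}

\begin{lemma}\label{lanal}
The set $Z_\lambda$ is a closed complex analytic subset of $\C^3$.
\end{lemma}
\begin{pf}
Let $U$ be an open ball in $\C^3$. Choose a finite set $S\subset\Lambda$ such that
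$|(k+m)^2-\lambda|\geq1+\|V\|_\infty$ for $k\in U$ and $m\notin S$. The equations
$((H(k)-\lambda)f)_m=0$ with $m\notin S$ determine $f$ from its restriction
$v\in\C^S$, linearly in $v$ and holomorphically in $k$. The remaining conditions in
(\ref{estat}) are finitely many equations which are homogeneous in $v$ and
holomorphic in $k$. Thus $Z_\lambda\cap U$ is the projection of an analytic subset
of the product of $U$ with a projective space. It is analytic by Remmert's proper
mapping theorem.
\end{pf}

We need three standard properties of a $\Lambda$-periodic closed analytic set
$\Sigma\subset\C^3$ without isolated points (see, for example, \cite{Chi}
\cite{GR}).
\begin{enumerate}
\item[{\bf I.}] A function $g$ which is holomorphic near $k\in\Sigma$ is either
constant on a neighbourhood of $k$ in $\Sigma$, or maps each such neighbourhood
onto a neighbourhood of $g(k)$.
\item[{\bf II.}] Neither $\Sigma$ nor its image $\Sigma/\Lambda$ in
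$\C^3/\Lambda\simeq(\C\setminus\{0\})^3$ has a non-empty subset which is compact
and relatively open.
\item[{\bf III.}] $\Sigma$ is locally path connected.
\end{enumerate}
Properties I and II give the maximum principle: if $K$ is a compact set which meets
$\Sigma$ and $\varphi$ is pluriharmonic near $\Sigma\cap K$, then the maximum of
$\varphi$ over $\Sigma\cap K$ is attained on the boundary of $K$.

The last ingredient concerns Hill's equation.

\begin{lemma}\label{lhill}
Let $b\in\Lambda\setminus\{0\}$ and $\theta,E\in\C$. Let $x=(x_j)_{j\in\Z}$ be a
non-zero sequence with $\sum j^4|x_j|^2<\infty$ and
\[
(\theta+j|b|)^2x_j+\sum_{l\in\Z}V_{(j-l)b}\,x_l=E\,x_j
\]
for all $j$. Then $\sum x_j^2$ and $\sum jx_j^2$ are not both zero.
\end{lemma}
\begin{pf}
The function $q(t)=\sum V_{jb}e^{ij|b|t}$ is real and even, with period
$T=2\pi/|b|$. Both $\psi(t)=\sum x_je^{i(\theta+j|b|)t}$ and
$\tilde\psi(t)=\psi(-t)$ solve $-\psi''+q\psi=E\psi$. The mean of $\psi\tilde\psi$
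over a period is $\sum x_j^2$. The Wronskian $\psi'\tilde\psi-\psi\tilde\psi'$ is
constant and so equals its mean $2i\sum(\theta+j|b|)x_j^2$.

Suppose both sums vanish. Then the Wronskian vanishes and $\tilde\psi=\pm\psi$.
Comparison of the Floquet multipliers gives $e^{2i\theta T}=1$. Hence $\psi$ has
period $2T$ and $E$ is real. An even, or odd, solution of a real equation with even
potential is a multiple of a real solution. So the mean of
$\psi\tilde\psi=\pm\psi^2$ is not zero, which is a contradiction.
\end{pf}

\section{Resonances}

In this section we examine the stationary quasimomenta with large imaginary part.
Replacing $V$ by $V-\lambda$ we take $\lambda=0$, and we write $Z=Z_0$.

Let $\tau$ be a large parameter and set $\ell=\tau^{1/100}$. The positive constants
$c,C$ and those implied by the $O$-notation depend only on $V$ and $\Lambda$. All
statements are made for $\tau$ above a threshold with the same dependence.

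Fix $y^0\in\R^3$ with $\big||y^0|-\tau\big|\leq\tau/10$. We assume throughout the
section that there is a primitive vector $b\in\Lambda$ with $|b|\leq\ell$ and
\begin{equation}
\{\nu\in\Lambda:\,|\nu|\leq\ell\,,\;|y^0\cdot\nu|\leq\ell^{12}\}\subset\Z b\;.
\label{erank}
\end{equation}
We use orthonormal coordinates with third axis along $b$, and we work in the region
\[
\Omega=\{k\in\C^3:\,|\im k-y^0|\leq2\ell^{10}\}\;.
\]
Three kinds of resonance have to be distinguished at a point $k\in\Omega$.

First, a site $m$ is {\em resonant} if $|(k+m)^2|<\ell$. Taking the real part shows
that $|k+m|\leq C\tau$ for such a site.

Secondly, a line of sites $m+\Z b$ is {\em tangent} if
\[
|(k_1+m_1)^2+(k_2+m_2)^2|\leq\ell^3\;,\qquad|\im k_3|\leq\ell^3\;.
\]
To each site $m$ associate the number $\mu=m_1-im_2$. These numbers form a lattice
in $\C$, and
\begin{equation}
|\mu|=|m\times b|/|b|\geq c/\ell\qquad\mbox{if }m\notin\Z b\;.\label{emu}
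\end{equation}
Set $s=k_1+ik_2$, $s'=k_1-ik_2$ and $y=\im k$. Then
\begin{equation}
(k_1+m_1)^2+(k_2+m_2)^2=(s+\overline\mu)(s'+\mu)\;,\qquad
s-\overline{s'}=2i(y_1+iy_2)\;.\label{ess}
\end{equation}
Suppose the line $\Z b$ is tangent. Then $|ss'|\leq\ell^3$ and $|s|+|s'|\geq\tau$.
After reversing the second axis if necessary, one has
\begin{equation}
|s|\geq\tau/2\;,\qquad|s'|\leq2\ell^3/\tau\;,\label{eorient}
\end{equation}
and then every resonant site $m$ satisfies
\begin{equation}
(k_3+m_3)^2+\mu s+|\mu|^2=O(\ell^3)\;.\label{epar}
\end{equation}

Thirdly, there is a much finer notion of resonance for a site which has no resonant
neighbours. Let $\cN=\{\nu\in\Lambda:0<|\nu|\leq\ell\}$ and let $p\in\C^3$ satisfy
$|(p+\nu)^2|>\ell/2$ for all $\nu\in\cN$. Let $G$ be the diagonal operator with
entries $1/(p+\nu)^2$ on $\cN$ and zero elsewhere, and let $e_0$ be the basis
vector at the origin. The operator $V$ is bounded for the norm
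$\|u\|_*=\|(1+|\nu|)^{6100}u\|$. So the equation $u=e_0-GVu$ is solved by a Neumann
series. The solution is holomorphic in $p$, is supported in $\cN\cup\{0\}$, and
satisfies
\begin{equation}
u_0=1\;,\qquad\|u-e_0\|_*\leq C/\ell\;,\qquad\|Vu\|_*\leq C\;.\label{eu}
\end{equation}
Moreover $H(p)u$ vanishes on $\cN$, and its restriction to $|\nu|>\ell$ has norm at
most $C\ell^{-6100}=C\tau^{-61}$. Define
\[
F(p)=(H(p)u)_0=\langle u,H(p)u\rangle=p^2+O(1)\;.
\]
The derivatives of $u$ are supported in $\cN$ and $H(p)$ is symmetric. Therefore
\begin{equation}
\nabla F(p)=2\sum_\nu(p+\nu)\,u_\nu^2\;.\label{egrad}
\end{equation}
We call a site $m$ {\em tuned} if $|(k+m+\nu)^2|\geq\ell$ for all $\nu\in\cN$ and
$|F(k+m)|\leq\tau^{-50}$. A tuned site has $(k+m)^2=O(1)$. Hence it is resonant,
and distinct tuned sites are more than $\ell$ apart. Note that tangency of a given
line and tuning of a given site are closed conditions on $k$.

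Null vectors are concentrated on tuned sites and tangent lines.

\begin{lemma}\label{lloc}
Let $k\in\Omega$, $H(k)f=0$ and $\|f\|=1$. Let $A$ be the set of resonant sites
with $|f_m|\geq\tau^{-10}$. Then $A$ is not empty, and each site of $A$ is tuned or
lies on a tangent line. If $d(m)$ denotes the distance from $m$ to $A$, then
\begin{equation}
\sum_m d(m)^2|f_m|^2\leq C\ell^{-2}\;.\label{eloc}
\end{equation}
\end{lemma}
\begin{pf}
At a non-resonant site $|f_m|\leq|(Vf)_m|/\ell$. There are $O(\tau^3)$ resonant
sites, at mutual distances $O(\tau)$, so the restriction of $f$ to those outside
$A$ has norm $O(\tau^{-8})$. Hence $A$ is not empty. Since $d(m)\leq d(n)+|m-n|$,
one has $\|d\,Vf\|\leq C(\|df\|+1)$. Thus
$\|df\|\leq C\ell^{-1}(\|df\|+1)+C\tau^{-7}$, and (\ref{eloc}) follows because
$\|df\|$ is finite.

Now take a site of $A$ and move it to the origin. If no site of $\cN$ is resonant,
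then with $u$ constructed for $p=k$ one has
\[
0=\langle H(k)u,f\rangle=F(k)f_0+O(\tau^{-61})\;,
\]
and the origin is tuned. If $\nu\in\cN$ is resonant then
$|2k\cdot\nu+\nu^2|<2\ell$. The imaginary part of this inequality gives
$|y^0\cdot\nu|\leq\ell^{12}$, so $\nu\in\Z b$ by (\ref{erank}). Consequently
$|k_3|\leq C\ell$ and $|k_1^2+k_2^2|\leq C\ell^2$, and the line $\Z b$ is tangent.
\end{pf}

Let $\cE$ be the set of $k\in\Omega$ at which three distinct sites are tuned or two
distinct lines are tangent. This set has small projections.

\begin{lemma}\label{lexc}
For each $j\in\{1,2,3\}$ the set $\{\im k_j:k\in\cE\}$ has outer measure at most
$3\ell^3$.
\end{lemma}
\begin{pf}
First suppose that two lines are tangent, say $\Z b$ and $m+\Z b$. Then one of
$s,s'$ is $O(\ell^3/\tau)$, and likewise one of $s+\overline\mu$, $s'+\mu$. By
(\ref{emu}) the small pair is either $s'$, $s+\overline\mu$ or $s$, $s'+\mu$. So
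(\ref{ess}) gives $2i(y_1+iy_2)=\pm\overline\mu+O(\ell^3/\tau)$. In $\Omega$ there
are only $O(\ell^{22})$ possible values of $\mu$. Thus these points contribute
measure $O(\ell^{25}/\tau)$ if $j=1,2$. If $j=3$ they contribute at most $2\ell^3$,
by the definition of tangency.

Next suppose that $m^{(1)},m^{(2)},m^{(3)}$ are distinct tuned sites. Set
$p_i=k+m^{(i)}$ and $d_{ij}=|m^{(i)}-m^{(j)}|$. By (\ref{eu}) and (\ref{egrad}),
\[
q_i:=\tfrac12\nabla F(p_i)=\beta_ip_i+\rho_i\;,\qquad
\beta_i=1+O(\ell^{-2})\;,\qquad\rho_i=\sum_{\nu\in\cN}\nu\,u_\nu^2=O(\ell^{-2})\;.
\]
Although $p_i$ is large, the relation $(p_i+\nu)^2u_\nu=-(Vu)_\nu$ shows that
\[
2p_i\cdot\rho_i=\sum_{\nu\in\cN}\big((p_i+\nu)^2-p_i^2-\nu^2\big)u_\nu^2=O(1)\;.
\]
For $i\neq j$ it follows that $p_j\cdot\rho_i=O(d_{ij})$, while
$2p_i\cdot p_j=-d_{ij}^2+O(1)$. Therefore
\[
q_i\cdot q_i=O(1)\;,\qquad
q_i\cdot q_j=-\tfrac12d_{ij}^2\big(1+O(\ell^{-1})\big)\quad(i\neq j)\;.
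\]
All three distances exceed $\ell$, so $d_{23}\leq2d_{12}d_{13}/\ell$, and similarly
for the other two. Expansion of the Gram determinant now gives
\[
\det(q_1,q_2,q_3)^2=-\tfrac14(d_{12}d_{13}d_{23})^2\big(1+O(\ell^{-1})\big)\;.
\]
Thus the differential of the map $k\mapsto(F(k+m^{(i)}))_{i=1,2,3}$ has determinant
at least one in modulus and norm $O(\tau)$. Its inverse has norm $O(\tau^2)$. The
map is holomorphic and $O(1)$ on the ball of radius $1/\tau$ about $k$. If the same
three sites are tuned at $k'$ and $|k'-k|\leq\tau^{-5}$, then Cauchy's estimates
yield
\[
|k'-k|\leq C\tau^2\big(\tau^{-50}+\tau^2|k'-k|^2\big)\;,
\]
and hence $|k'-k|\leq C\tau^{-48}$.

By periodicity we may restrict $\re k$ to a bounded cell. This part of $\Omega$ is
covered by $\tau^{31}$ sets of diameter $\tau^{-5}$, and only $O(\tau^9)$ triples
of sites can be tuned in it. So the points with three tuned sites contribute
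measure $O(\tau^{-8})$.
\end{pf}

Outside $\cE$ the vanishing of the current leaves only one configuration.

\begin{prop}\label{pconf}
If $k\in Z\cap\Omega$ and $k\notin\cE$, then there is a tangent line and there are
two distinct tuned sites which do not lie on it.
\end{prop}
\begin{pf}
Suppose the statement fails along a sequence $\tau\to\infty$. For each member of
the sequence let $f$ be a unit vector satisfying (\ref{estat}), let $A$ be as in
Lemma~\ref{lloc}, and set $W=\sum f_n^2$. The vanishing of the current means that
\begin{equation}
Wk=-\sum_n n\,f_n^2\;.\label{efirst}
\end{equation}
For any site $m$ one has $|n-m|^2=(k+n)^2+(k+m)^2-2(k+n)\cdot(k+m)$. Multiplying by
$f_n^2$, summing, and using both equations in (\ref{estat}), we find
\begin{equation}
\sum_n|n-m|^2f_n^2=(k+m)^2\,W-\langle f,Vf\rangle\;.\label{esecond}
\end{equation}

\step{1}
Assume that no site of $A$ lies on a tangent line. Then $A$ consists of one or two
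tuned sites. If $A=\{0\}$ then (\ref{eloc}) gives $|W|\geq1/2$ and shows that the
right side of (\ref{efirst}) is $O(\ell^{-2})$. This is impossible because
$|k|\geq\tau/2$. If $A=\{m,m'\}$ then (\ref{eloc}) and (\ref{esecond}) give
\[
|m'-m|^2\big(f_{m'}^2+O(\ell^{-2})\big)=O(1)\;.
\]
So $f_{m'}=O(1/\ell)$, and in the same way $f_m=O(1/\ell)$. This contradicts
$\|f\|=1$.

\step{2}
We may now assume that $0\in A$ and that $\Z b$ is tangent. It is the only tangent
line, so the sites of $A$ outside it are tuned. By supposition there is at most one
of them. We show that it can be neglected.

Set $A_0=A\cap\Z b$. Resonance and tangency imply that $|k_3|\leq C\ell^{3/2}$ and
that $|n|\leq C\ell^{3/2}$ for $n\in A_0$. If $A$ has a site $m\notin\Z b$, let $N$
be the set of sites $n$ with $d(n)=|n-m|$. Otherwise let $N$ be empty. By
(\ref{eloc}),
\begin{equation}
\sum_{n\notin N\cup A_0}|n|\,|f_n|^2\leq C\ell^{-1/2}\;,\qquad
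\sum_{n\notin N}|n|^2|f_n|^2\leq C\ell^3\;.\label{erest}
\end{equation}
If $m$ exists then (\ref{emu}), (\ref{eorient}) and (\ref{epar}) give
$|m|^2\geq c\tau/\ell$. Set $\alpha=\sum_{n\in N}f_n^2$. Applying (\ref{esecond})
at the origin, and using (\ref{eloc}) and (\ref{erest}), we obtain
\[
|m|^2\alpha+O(|m|\,\ell^{-2})=\sum_{n\in N}|n|^2f_n^2=O(\ell^3)\;.
\]
Thus $|m|\alpha=O(\ell^{-2})$. Another use of (\ref{eloc}) shows that
$\sum_{n\in N}nf_n^2$ and $f_m^2$ are both $O(\ell^{-2})$. So, whether or not $m$
exists,
\begin{equation}
\sum_{n\notin A_0}|f_n|^2=O(\ell^{-2})\;,\qquad
\sum_{n\notin A_0}n\,f_n^2=O(\ell^{-1/2})\;.\label{eoff}
\end{equation}
Now (\ref{efirst}) gives $W=O(\ell^{3/2}/\tau)$, and its third component then gives
$\sum n_3f_n^2=O(\ell^3/\tau)$. Set $x_j=f_{jb}$ if $jb\in A_0$ and $x_j=0$
otherwise. We conclude that
\begin{equation}
\|x\|=1+O(\ell^{-2})\;,\qquad\sum_jx_j^2=O(\ell^{-2})\;,\qquad
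\sum_jj\,x_j^2=O(\ell^{-1/2})\;.\label{emom}
\end{equation}

\step{3}
The quadratic polynomial $j\mapsto(k+jb)^2$ has leading coefficient $|b|^2\geq c$
and roots of size $O(\ell^{3/2})$. Let $j_+$ and $j_-$ be integers nearest to the
real parts of the roots. Since $(k+jb)^2f_{jb}=-(Vf)_{jb}$, one has
\begin{equation}
\sum_j(j-j_+)^2(j-j_-)^2|x_j|^2\leq C\;,\label{etight}
\end{equation}
and (\ref{emom}) gives $\sum(j-j_\pm)x_j^2=O(\ell^{-1/2})$. It follows that
$(j_+-j_-)x_{j_\pm}^2=O(1)$. If $|j_+-j_-|$ tended to infinity along a subsequence,
this bound and (\ref{etight}) would force $\|x\|\to0$. So $|j_+-j_-|$ is bounded.

Move the site $j_-b$ to the origin. By (\ref{etight}) the sums $\sum j^4|x_j|^2$
are then bounded. Along a subsequence $x$ converges to a unit vector $x^\infty$
with
\[
\sum_jj^4|x_j^\infty|^2<\infty\;,\qquad
\sum_j(x_j^\infty)^2=\sum_jj\,(x_j^\infty)^2=0\;.
\]
The last two relations require at least three non-zero entries. The polynomial
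$(k+jb)^2=k^2+2j\,k\cdot b+j^2|b|^2$ is bounded at the corresponding three
integers, so its coefficients are bounded. Along a further subsequence $b$ is
constant, $k_3\to\theta$ and $k_1^2+k_2^2\to-E$ for some $\theta,E\in\C$. By
(\ref{eoff}) we can pass to the limit in the equations $(H(k)f)_{jb}=0$. This shows
that $x^\infty$ solves the equation of Lemma~\ref{lhill}, and so contradicts that
lemma.
\end{pf}

The remaining configuration cannot persist over a long distance.

\begin{lemma}\label{ldiam}
Fix a line $L$ of sites parallel to $b$ and two distinct sites $m,m'\notin L$. The
set of $k\in\Omega$ at which $L$ is tangent and $m,m'$ are resonant is covered by
four sets of diameter $O(\ell^7)$.
\end{lemma}
\begin{pf}
We may take $L=\Z b$. There are two possible orientations of the second axis, so it
suffices to cover the points satisfying (\ref{eorient}) by two sets on which $k_3$
and $s$ vary by $O(\ell^7)$. Let $\mu,\mu'$ correspond to $m,m'$, labelled so that
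$|\mu|\leq|\mu'|$, and set $n=m'-m$. Subtraction of the two relations (\ref{epar})
gives
\begin{equation}
n_3(2k_3+m_3+m_3')+(\mu'-\mu)s+|\mu'|^2-|\mu|^2=O(\ell^3)\;.\label{ediff}
\end{equation}

First assume $\mu=\mu'$. Then $|n_3|=|n|\geq c$ and
$k_3+m_3=-n_3/2+O(\ell^3/|n|)$. So $k_3$ varies by $O(\ell^3)$ and
$(k_3+m_3)^2=|n|^2/4+O(\ell^6)$. By (\ref{epar}) and (\ref{emu}), $s$ varies by
$O(\ell^7)$.

Secondly assume $D=|\mu'-\mu|\neq0$, so that $c/\ell\leq D\leq|n|$. Elimination of
$s$ from the two relations (\ref{epar}) gives $Q(k_3)=O(\ell^3|\mu'|)$, where
\[
Q(t)=\mu'(t+m_3)^2-\mu(t+m_3')^2+\mu\mu'(\overline\mu-\overline{\mu'})\;.
\]
The discriminant of $Q$ is $4\mu\mu'(n_3^2+D^2)=4\mu\mu'|n|^2$. Hence $|Q(t)|$ is
at least $|\mu\mu'|^{1/2}|n|$ times the distance from $t$ to the nearer root.
Moreover $|\mu'/\mu|^{1/2}\leq1+D/|\mu|\leq C\ell D$. So $k_3$ lies within
$C\ell^4D/|n|$ of one of the two roots. Near each root $k_3$ therefore varies by
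$O(\ell^4)$, and (\ref{ediff}) shows that the same is true of $s$.
\end{pf}

\section{Band edges}

We now combine the estimates of Section~3 with the maximum principle.

\begin{thm}\label{tmain}
Let $V$ be a real, even $C^\infty$-function on $\R^3$ which is periodic with
respect to a lattice. Then for each $\lambda\in\R$ the set $Z_\lambda$ of
stationary quasimomenta is a closed discrete subset of $\C^3$.
\end{thm}
\begin{pf}
Again take $\lambda=0$. Suppose that $Z$ is not discrete, and let $\Sigma$ be the
union of its irreducible components of positive dimension. By Lemma~\ref{lanal}
this is a periodic analytic set without isolated points. The set $\im\Sigma$ is
closed, by periodicity, and unbounded, by Property~II. Choose
$\hat y\in\im\Sigma$ with $\tau=|\hat y|$ large, and set $\ell=\tau^{1/100}$.

\step{1}
We first find a $y^0\in\im\Sigma$ to which Section~3 applies.

By an axis we mean a line $\R(\nu\times\nu')$, where $\nu,\nu'\in\Lambda$ are
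independent and have length at most $\ell$. Let $B$ be the closed ball of radius
$\ell^{95}$ about $\hat y$. We claim that some $y^0\in B\cap\im\Sigma$ has distance
greater than $\ell^{20}$ from every axis. This suffices. Indeed, if two independent
vectors $\nu,\nu'$ belonged to the left side of (\ref{erank}), then the identity
$y^0\times(\nu\times\nu')=(y^0\cdot\nu')\nu-(y^0\cdot\nu)\nu'$ would place $y^0$
within $C\ell^{13}$ of an axis. So (\ref{erank}) holds for a suitable $b$, which
can be taken to be a shortest vector of $\Lambda$ if the left side is $\{0\}$.

Suppose the claim is false. The vectors $\nu\times\nu'$ lie in a fixed lattice and
have length at most $\ell^2$. So distinct axes make an angle of at least
$c\ell^{-4}$, and only one axis comes within $\ell^{20}$ of $B$. For the rest of
this step take it as the third coordinate axis and write $y=(y',y_3)$. Thus
$|y'|\leq\ell^{20}$ on $B\cap\im\Sigma$. Set
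\[
\varepsilon=8\ell^{-150}\;,\qquad\sigma=\ell^{-60}\;,\qquad
\Phi(y)=|y'|^2-\varepsilon(y_3-\hat y_3)^2\;.
\]
Let $y^*=\im k^*$, with $k^*\in\Sigma$, maximize $\Phi$ on $B\cap\im\Sigma$. Since
$\Phi(y^*)\geq\Phi(\hat y)\geq0$, one has $|y^*-\hat y|\leq\ell^{95}/2$. Hence
$\Phi(y^*+\im z)\leq\Phi(y^*)$ whenever $k^*+z\in\Sigma$ and $|z|\leq3$. Because
$2|\im z'|^2=|z'|^2-\re(z'\cdot z')$, this inequality implies
\begin{equation}
g(z):=\nabla\Phi(y^*)\cdot\im z-\tfrac12\re(z'\cdot z')
\leq\varepsilon|z_3|^2-\tfrac12|z'|^2\;.\label{eg}
\end{equation}
The function $g$ is pluriharmonic and $g(0)=0$.

Next let $k^*+z\in\Sigma$ with $|z'|\leq\sigma$ and $|z_3|\leq2$. Since $H(k^*+z)$
has a null vector, there is a site $m$ with $|(k^*+z+m)^2|\leq\|V\|_\infty$. Set
$p=k^*+m$. Then $|p|\leq C\tau$ and $p^2=O(\tau)$. So $\re p$ lies within a bounded
distance of the circle $\{x:x\cdot y^*=0,\,|x|=|y^*|\}$, and there are only
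$O(\tau)$ possible sites $m$. Moreover
\[
(z_3+p_3)^2+p'\cdot p'=O(\tau\sigma)\;,\qquad|z_3+p_3|\geq\tau/2\;.
\]
The distance from $z_3$ to the farther root of this quadratic is at least
$|z_3+p_3|$, so the distance to the nearer root is $O(\sigma)$. Thus $z_3$ is
confined to $O(\tau)$ discs of radius $O(\sigma)$. Since $\tau\sigma^2=\ell^{-20}$,
there is a $w\in\C$ with $|w|\leq1/2$ such that $|z_3-w|\geq\sigma$ for all the
points under consideration.

Now consider
\[
\varphi(z)=g(z)-10\,\varepsilon\log|z_3-w|
\]
on the part of $\Sigma-k^*$ where $|z'|\leq\sigma$ and $|z_3-w|\leq1$. It is
pluriharmonic near this set, and $\varphi(0)\geq10\,\varepsilon\log2>6\varepsilon$.
If $|z_3-w|=1$ then $\varphi\leq3\varepsilon$ by (\ref{eg}). If $|z'|=\sigma$ then
\[
\varphi\leq3\varepsilon-\sigma^2/2+10\,\varepsilon\log(1/\sigma)<0\;.
\]
This contradicts the maximum principle and proves the claim.

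\step{2}
Adopt the coordinates and notation of Section~3 for this $y^0$, and set
$R=\ell^{10}$. We next find a slice of $\Sigma$ which avoids $\cE$.

By Properties II and III each component of $\Sigma/\Lambda$ is path connected and
has unbounded imaginary part. So there is a path in $\im\Sigma$ which runs from
$y^0$ to the sphere $|y-y^0|=R$ and stays inside it. Along this path some
coordinate $y_j$ covers an interval of length $R/2>3\ell^3$. By Lemma~\ref{lexc}
there is a $k^1\in\Sigma$ with $|\im k^1-y^0|\leq R$ such that the slice
\[
\Sigma_1=\{k\in\Sigma:\,\im k_j=\im k^1_j\}
\]
does not meet $\cE$.

\step{3}
The compact set $X=\{k\in\Sigma_1:|k-k^1|\leq R\}$ lies in $\Omega\setminus\cE$. By
Proposition~\ref{pconf} each of its points has exactly one tangent line and exactly
two tuned sites, and these sites are not on the line. Classify the points of $X$ by
this line and this pair of sites. There are finitely many classes. They are closed
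and disjoint, and hence open in $X$. By Lemma~\ref{ldiam} the class of $k^1$ misses
the sphere $|k-k^1|=r$ for some $r$ with $0<r<R$. Let $Y$ be the part of the class
inside this sphere. Then $Y$ is non-empty, compact and open in $\Sigma_1$.

Let $Y'$ be the set of points at which $\re k_j$ attains its maximum over $Y$. At a
point of $Y'$ the second alternative in Property~I cannot hold for the function
$k_j$, since it would produce points of $Y$ with larger $\re k_j$. So $k_j$ is
constant on a neighbourhood of the point in $\Sigma$. A sufficiently small such
neighbourhood lies in $\Sigma_1$, hence in $Y$, and hence in $Y'$. Thus $Y'$ is
compact and open in $\Sigma$. This contradicts Property~II.
\end{pf}

In the following corollaries $V$ satisfies the hypotheses of the theorem.

\begin{cor}\label{cedge}
If $\lambda$ is an endpoint of a gap in the spectrum of $-\Delta+V$, then
\[
\{k\in\R^3/\Lambda:\,\lambda_n(k)=\lambda\mbox{ for some }n\}
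\]
is a finite set.
\end{cor}
This follows from Lemma~\ref{ledge} and Theorem~\ref{tmain}, because the torus is
compact.

The theorem also applies inside the spectrum, where the critical points of the band
functions give rise to the van Hove singularities.

\begin{cor}\label{chove}
For each $E\in\R$ there are only finitely many pairs $(k,n)$, with
$k\in\R^3/\Lambda$, such that $\lambda_n(k)\leq E$, the eigenvalue $\lambda_n(k)$
is simple, and $\nabla\lambda_n(k)=0$.
\end{cor}
\begin{pf}
Near any point of $(\R^3/\Lambda)\times\R$ the eigenvalues are, with multiplicity,
the zeros in $\lambda$ of a real analytic function $P(k,\lambda)$, namely the
characteristic polynomial of $H(k)$ on the range of a suitable spectral projection.
The points $(k,\lambda_n(k))$ in question are given by $P=0$, $\nabla_kP=0$,
$\partial_\lambda P\neq0$ and $\lambda\leq E$. They form a relatively compact
semianalytic set, and such a set is a finite union of connected analytic manifolds
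(\cite{BM}, Section~2). On each manifold $dP=0$, so $d\lambda=0$ and $\lambda$ is
constant. By Lemma~\ref{ledge} and Theorem~\ref{tmain} each manifold is a point.
\end{pf}

Kuchment and Pinchover \cite{KP} proved that if the set in Corollary~\ref{cedge} is
finite, then the solutions of $(-\Delta+V)\psi=\lambda\psi$ with a given polynomial
growth form a finite-dimensional space. Hence one has the Liouville property at
each edge.

\begin{cor}
If $\lambda$ is an endpoint of a spectral gap and $N\geq0$, then the space of
solutions of $(-\Delta+V)\psi=\lambda\psi$ on $\R^3$ with
$\sup_x(1+|x|)^{-N}|\psi(x)|<\infty$ is finite-dimensional.
\end{cor}

\section{Concluding remarks}

Corollary~\ref{cedge} extends to isotropic operators
\[
H'=\rho^{-1}(-\nabla\cdot a\nabla+U)
\]
on $L_2(\R^3;\rho\,dx)$, where $a$, $\rho$ and $U$ are real, smooth, even and
periodic, and $a,\rho>0$. These include the operators of acoustics and the
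Laplacians of conformally flat metrics. Let $\lambda$ be a gap edge of $H'$. The
substitution $\psi\mapsto a^{1/2}\psi$ transforms the form of $H'-\lambda$, with
any Bloch boundary condition, into that of $-\Delta+V$ with
\[
V=a^{-1/2}\Delta a^{1/2}+(U-\lambda\rho)/a\;.
\]
By the minimax principle the $n$-th Bloch eigenvalues of $H'-\lambda$ and
$-\Delta+V$ have the same sign, and vanish together, for each $n$ and $k$. So zero
is a gap edge of $-\Delta+V$, and it is attained at the same quasimomenta.

The symmetry of $V$ is essential to the proof. For a general potential the current
is $\sum(k+m)f_mf'_m$, where $f'$ is an eigenvector of the transpose of $H(k)$. At
complex $k$ the vectors $f$ and $f'$ could be concentrated on different resonant
sites. The current would then be small without any cancellation, and Step~1 of the
proof of Proposition~\ref{pconf} would give no contradiction. We have not been able
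to exclude this. Whether Corollary~\ref{cedge} holds for every smooth real
potential on $\R^3$ remains open.

Finally, Theorem~\ref{tmain} does not extend to dimensions $d\geq4$, even for
$V=0$. Take $\Lambda=\Z^d$ with standard basis $e_1,\ldots,e_d$, and let $f$ have
the entries $1,i,i,1$ at the sites $0$, $e_1$, $e_2$, $e_1+e_2$ and vanish
elsewhere. Then (\ref{estat}) holds for all $k=(-1/2,-1/2,k')$ with
$k'\cdot k'=\lambda-1/2$, and these points form a set of complex dimension $d-3$.
The example does not produce a degenerate gap edge, but it shows that a proof of
Corollary~\ref{cedge} in higher dimensions would have to use more than the
existence of one Bloch wave with vanishing current.

\begin{thebibliography}{BKT91}

\bibitem[BKT91]{BKT}
{\sc B\"attig, D., Kn\"orrer, H., {\rm and} Trubowitz, E.}, A directional
compactification of the complex Fermi surface.
{\em Compositio Math.} {\bf 79} (1991), 205--229.

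\bibitem[BM88]{BM}
{\sc Bierstone, E., {\rm and} Milman, P.~D.}, Semianalytic and subanalytic sets.
{\em Publ.\ Math.\ IH\'ES} {\bf 67} (1988), 5--42.

\bibitem[Chi89]{Chi}
{\sc Chirka, E.~M.}, {\em Complex analytic sets}. Kluwer, Dordrecht, 1989.

\bibitem[ERT84]{ERT}
{\sc Eskin, G., Ralston, J., {\rm and} Trubowitz, E.}, On isospectral periodic
potentials in $\R^n$. {\em Comm.\ Pure Appl.\ Math.} {\bf 37} (1984), 647--676.

\bibitem[FKT90]{FKT}
{\sc Feldman, J., Kn\"orrer, H., {\rm and} Trubowitz, E.}, The perturbatively
stable spectrum of a periodic Schr\"odinger operator.
{\em Invent.\ Math.} {\bf 100} (1990), 259--300.

\bibitem[FK18]{FK1}
{\sc Filonov, N., {\rm and} Kachkovskiy, I.}, On the structure of band edges of
2-dimensional periodic elliptic operators.
{\em Acta Math.} {\bf 221} (2018), 59--80.

\bibitem[FK24]{FK2}
{\sc Filonov, N., {\rm and} Kachkovskiy, I.}, On spectral bands of discrete
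periodic operators. {\em Commun.\ Math.\ Phys.} {\bf 405} (2024).

\bibitem[GR84]{GR}
{\sc Grauert, H., {\rm and} Remmert, R.}, {\em Coherent analytic sheaves}.
Springer-Verlag, Berlin, 1984.

\bibitem[Kar97]{Kar}
{\sc Karpeshina, Y.~E.}, {\em Perturbation theory for the Sch
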